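# Completeness of quasinormal modes in the rotating Kerr spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quasinormal modes of the scalar wave equation are complete on every rotating Kerr black hole, $0<|a|\le m$. Their finite linear combinations are dense among all smooth solutions in the domain of outer communication. Their radiation fields are jointly dense on the future halves of the event horizon and of null infinity. The main step is to construct sequences of highly damped modes whose radial parts alternate in parity. For this we turn the boundary condition at the horizon into a connection problem in the complex plane.

## 1. Introduction

A perturbed black hole rings at a discrete set of complex frequencies. The corresponding solutions, the quasinormal modes, are the templates with which ringdown signals are fitted. Their mathematical study began with Bachelot and Motet-Bachelot [BM93] and Sá Barreto and Zworski [SZ97]. For a positive cosmological constant, asymptotic expansions in these modes are due to Bony and Häfner [BH08], Dyatlov [D12] and Vasy [V13]. For the Kerr spacetime, a rigorous definition was given only recently, by Stucker [S24] and by Gajic and Warnick [GW24].

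It is an old question whether the modes are complete, and the question has two meanings. The first is that a solution should equal its residue series. This holds for some model potentials [CLSY96, B99], but not in general [W22]. For asymptotically flat black holes it fails because of the branch cut of the resolvent [L86]. For recent work on where the series converges, see [AW26, CKB26]. The second meaning, the usual one for non-self-adjoint problems, is that the modes should span a dense subspace. The branch cut is commonly taken to rule out completeness altogether. We know of no result on density for a rotating Kerr black hole, where even the angular parts of the modes depend on the frequency.

In this paper we prove density for all rotating Kerr black holes, including the extremal ones. Petersen and Vasy [PV21] observed that a mode can be viewed, near a horizon, as a mode for the Killing vector field which is lightlike on that horizon. Its equation is then of Keldysh type, and smoothness implies analyticity [GZ21]. In a similar spirit, we replace the boundary condition by single-valuedness around the horizon in the complex $r$-plane. For separated modes this reduces to Frobenius theory, and as a formal device it is the monodromy method of Motl and Neitzke [MN03]. The new points are a rigorous solution of the resulting connection problem for all $0<|a|\le m$, the continuation of the angular functions almost up to real frequencies, and the use of an alternating sign in the solution to prove completeness.

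We first state the results. Section 2 treats the separated equations, and Section 3 constructs paths in the complex plane. Section 4 produces the highly damped modes. The two completeness theorems are proved in Sections 5 and 6, using a uniqueness lemma from the appendix.

### 1.1. The Kerr spacetime

Fix $m$ and $a$ with $0<|a|\le m$, and let $r_C\le r_e$ be the roots of
$$\mu(r):=r^2-2mr+a^2 .$$
In Boyer–Lindquist coordinates, the domain of outer communication is
$$M:=\mathbb R_t\times(r_e,\infty)_r\times S^2_{\phi,\theta}.$$
With $x=\cos\theta$, the wave equation is $Pu=0$, where
$$P:=(r^2+a^2x^2)\Box_g=\partial_r\mu\partial_r+\Delta_{S^2}+a^2(1-x^2)\partial_t^2+2a\partial_t\partial_\phi-\frac1\mu\big((r^2+a^2)\partial_t+a\partial_\phi\big)^2 .$$
Let $r_*$ and $\phi_\sharp$ be any real primitives of $(r^2+a^2)/\mu$ and $a/\mu$. Put $t_\pm:=t\pm r_*$ and $\phi_*:=\phi+\phi_\sharp$. The coordinates $(t_+,r,\phi_*,\theta)$ extend analytically over the future event horizon. The Killing vector field which is lightlike there is
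$$W:=\partial_t+\omega_H\partial_\phi,\qquad \omega_H:=\frac a{r_e^2+a^2}.$$

**Definition 1.1.** Let $u=e^{-i\sigma t}\,Y(\phi,\theta)R(r)\ne0$ solve $Pu=0$, where $Y\in C^\infty(S^2)$, $\partial_\phi Y=ikY$, and $\sigma\ne0$ is given an argument in $(-\pi,2\pi)$. We call $u$ a *quasinormal mode* if the following hold.

1. The continuation of $R$ along large circles to a ray $\arg r=\beta$, with $0<\beta+\arg\sigma<\pi$, decays at infinity.
2. If $|a|<m$, then $u$ extends smoothly over the future event horizon. If $|a|=m$, then $\sigma-k\omega_H$ is also given an argument in $(-\pi,2\pi)$, and the continuation of $R$ to a ray $\arg(r-r_e)=-\beta'$, with $0<\beta'+\arg(\sigma-k\omega_H)<\pi$, decays as $r\to r_e$.

The mode is *on the principal sheet* if these arguments lie in $(-\pi/2,3\pi/2)$.

These are the analytic continuations in $\sigma$ of the decay conditions for $\operatorname{Im}\sigma>0$. For $|a|<m$, this is the separated form of the definition by complex scaling in [S24], with the same range of $\arg\sigma$. Our first main result is the following:

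**Theorem 1.2.** *Let $0<|a|\le m$ and $c\ge0$. The finite linear combinations of quasinormal modes with $\operatorname{Im}\sigma<-c$ are dense in*
$$\{u\in C^\infty(M): Pu=0\},$$
*with respect to uniform convergence of all derivatives on compact sets.*

A mode with $\operatorname{Im}\sigma<0$ has two radiation fields, which are functions of $s>0$ and a point of $S^2$:
$$u_H:=\lim_{r\to r_e}u\ \text{ at fixed } (t_+,\phi_*,\theta),\ t_+=s,\qquad u_I:=\lim_{r\to\infty}ru\ \text{ at fixed } (t_-,\phi,\theta),\ t_-=s .$$
Our second main result is global in time:

**Theorem 1.3.** *Let $0<|a|\le m$, $c\ge0$ and $N\in\mathbb N_0$. The pairs $(u_H,u_I)$, where $u$ ranges over the quasinormal modes with $\operatorname{Im}\sigma<-c$, span a dense subspace of*
$$H^N(\mathbb R_+\times S^2)\oplus H^N(\mathbb R_+\times S^2).$$

For $N=1$ this norm controls the energy fluxes that appear in the scattering theory of [DRS18]. In particular, a waveform with a polynomial tail can be approximated by finitely many modes for all $t_->0$ at once, while the signal on the horizon is prescribed independently.

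**Remark 1.4.** Both theorems assert density. They do not assert that a residue series converges. We treat only scalar waves and $a\neq0$. All the modes we use with $k\ne0$ are on the principal sheet. The frequencies of those with $k=0$ approach the negative imaginary axis, and we do not decide on which side of it they lie. For the axisymmetric part of a solution it therefore matters that Definition 1.1, like [S24], allows continuation slightly across that axis.

### 1.2. Highly damped modes

The polynomial
$$Q(r):=(r^2+a^2)^2-a^2\mu(r)=r(r^3+a^2r+2ma^2)$$
has the roots $0$, $r_3<0$, and $r_1,\bar r_1$ with $\operatorname{Im}r_1>0$. Define
$$T:=2\pi m-\frac12\int_{r_3}^0\frac{\sqrt{-Q}}{\mu}\,dr,\qquad \varpi:=\frac{ma}{T}\int_{r_3}^0\frac{|r|\,dr}{\mu\sqrt{-Q}} .$$
On $(r_3,0)$ we have $-Q\le a^2\mu\le\mu^2$, and $|r_3|<2m$. Hence $T>0$, and $\varpi$ has the sign of $a$. Both completeness theorems rest on our third main result:

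**Theorem 1.5.** *Let $0<|a|\le m$, $k\in\mathbb Z$ and $j\in\mathbb N_0$. There are $d\in\mathbb R$ and a sequence of quasinormal modes, whose angular parts are the spheroidal functions $Y_{kj}(i\sigma_n)$ of Section 2, such that*
$$\sigma_n=-k\varpi-i\Big(\frac{\pi n}{2T}+d\Big)+o(1),\qquad n\to\infty .$$
*If $k\neq0$, they are on the principal sheet.*

For $|a|<m$, this asymptotic law was found numerically by Berti, Cardoso and Yoshida [BCY04]. It was derived by formal WKB arguments by Keshet and Hod [KH07] and Keshet and Neitzke [KN08]; see also [H26]. The role of the turning points $r_1,\bar r_1$ is taken from [KH07, KN08].

The frequencies in Theorem 1.5 violate the Blaschke condition, as in the classical Müntz–Szász theorem. This alone is not enough, since the radial equation has two solutions and each mode supplies only one. We show that consecutive modes supply asymptotically independent solutions, and that no holomorphic function of the relevant growth can follow this alternation.

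## 2. Separated modes

Write $\sigma=-i\tau$. The function $u=e^{-\tau t}YR$, with $\partial_\phi Y=ikY$, solves $Pu=0$ if
$$(-\Delta_{S^2}+a^2\tau^2x^2)Y=EY \tag{2.1}$$
and
$$D^2R=qR,\qquad D:=\mu\partial_r, \tag{2.2}$$
where, with $K:=(r^2+a^2)\tau-iak$,
$$q:=K^2+\mu(E-a^2\tau^2+2iak\tau)=\tau^2Q-4imakr\tau+E\mu-a^2k^2 .$$
The Wronskian $[R,\tilde R]:=R\,D\tilde R-\tilde R\,DR$ of two solutions is constant.

### 2.1. The horizon

Suppose that $|a|<m$, and let $\kappa=\mu'(r_e)/(2(r_e^2+a^2))$ be the surface gravity. Then
$$Wu=-\kappa z\,u,\qquad z:=\frac{\tau-ik\omega_H}{\kappa}.$$
Let $\mathcal M$ denote the continuation of solutions of (2.2) once counterclockwise around $r_e$. It preserves the Wronskian, so $\det\mathcal M=1$.

**Lemma 2.1.** *Let $\operatorname{Re}z>0$. Then $u$ extends smoothly over the future event horizon if and only if $\mathcal MR=e^{-i\pi z}R$.*

*Proof.* We have $u=e^{-\tau t_+}Y(\phi_*,\theta)F(r)$, where $F=e^{\tau r_*-ik\phi_\sharp}R$ solves the Keldysh type equation
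$$\partial_r(\mu\partial_rF)-2K\partial_rF-(K'+E-a^2\tau^2+2iak\tau)F=0 .$$
Its exponents at $r_e$ are $0$ and $z$, so $F$ is bounded in every sector at $r_e$. The factor $e^{\tau r_*-ik\phi_\sharp}$ has monodromy $e^{i\pi z}$. The stated condition therefore says that $F$ is single-valued, or equivalently holomorphic at $r_e$. This implies that $u$ is smooth. Conversely, a smooth mode is analytic at the horizon [PV21]. ∎

### 2.2. The angular equation

Fix $k$. For real $\tau$, (2.1) is a self-adjoint Sturm–Liouville problem. Its eigenvalues $E_{k0}<E_{k1}<\dots$ are simple and real analytic in $\tau\in\mathbb R$. The eigenfunction $Y_{kj}=e^{ik\phi}S_{kj}(x)$ has parity $(-1)^j$ in $x$. We normalize it by $S_{kj}(0)=1$ for even $j$ and $S_{kj}'(0)=1$ for odd $j$.

For each real $\tau$, the $Y_{kj}(\tau)$ form an orthogonal basis of $L^2(S^2)$. The classical asymptotics of prolate spheroidal functions [MS54] give
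$$E_{kj}(\tau)=(2j+1)|a|\tau+O(1),\qquad \tau\to+\infty. \tag{2.3}$$
We need these functions in almost the whole right half-plane.

**Proposition 2.2.** *For each $k,j$ there are $\gamma\in(\frac12,1)$ and $C>0$ such that $E_{kj}$ and $Y_{kj}$ extend holomorphically to*
$$\Omega:=\{\operatorname{Re}\tau>|\tau|^\gamma,\ |\tau|>C\}.$$
*In $\Omega$ we have $E_{kj}=(2j+1)|a|\tau+o(|\tau|)$ and $\|Y_{kj}\|_{C^N}\le C_Ne^{C_N\operatorname{Re}\tau}$ for all $N$.*

*Proof.* Write $|a|\tau=e^{i\vartheta}/h$ with $h>0$, and put $\eta=\cos\vartheta$ and $y=x/\sqrt h$. In $\Omega$ we have $\eta\ge|\tau|^{\gamma-1}$. Let $E=\zeta|a|\tau$ be an eigenvalue with $|\zeta|\le2j+2$. Its eigenfunction, normalized for now in $L^2(dy)$, satisfies
$$-e^{-i\vartheta}\partial_y(1-hy^2)\partial_yS+e^{-i\vartheta}\frac{hk^2}{1-hy^2}S+e^{i\vartheta}y^2S=\zeta S. \tag{2.4}$$

**Step 1: Concentration at the equator.** Put
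$$m_n=\int y^{2n}|S|^2dy,\qquad d_n=\int y^{2n}(1-hy^2)|\partial_yS|^2dy .$$
Pairing (2.4) with $y^{2n}S$ and taking real parts gives
$$\eta(d_n+m_{n+1})\le(2j+2)m_n+2n\sqrt{d_nm_{n-1}} .$$
By induction, $d_n+m_{n+1}\le C_n\eta^{-n-1}$.

Let $U=\chi(x)S$, where $\chi$ is a smooth cutoff supported in $|x|<\frac12$ and equal to $1$ near $0$. Then $\|U\|\ge\frac12$ for small $h$. Differentiating (2.4), we see that each Schwartz seminorm of $U$, as a function of $y$, is $O(\eta^{-N})$ for some $N$. Moreover, in each seminorm,
$$(B-\zeta)U=O(h\eta^{-N}),\qquad B:=-e^{-i\vartheta}\partial_y^2+e^{i\vartheta}y^2 .$$
Here the cutoff errors are included, since they are supported where $hy^2$ is bounded below.

**Step 2: Location of the eigenvalues.** Let $A_\pm=e^{i\vartheta/2}y\mp e^{-i\vartheta/2}\partial_y$. Then
$$(B+2n)A_-^n=A_-^nB,\qquad A_+^nA_-^n=\prod_{l=0}^{n-1}(B-2l-1).$$
Take $n=j+2$. Since $B$ is accretive and $\operatorname{Re}(2n-\zeta)\ge2$, the first identity gives $\|A_-^nU\|=O(h\eta^{-N})$. Applying the second to $U$ and pairing with $U$, we get
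$$\prod_{l=0}^{j+1}(\zeta-2l-1)=O(h\eta^{-N}),$$
where $N$ now depends only on $j$. Choose $\gamma$ with $(1-\gamma)N<\frac12$. Then $\zeta$ lies within $o(1)$ of an odd integer.

For large $C$ there is thus no eigenvalue on the circle $|\zeta-(2j+1)|=1$. The Riesz projection of the enclosed disc has constant rank on the connected set $\Omega$, and this rank is one by (2.3). This gives the extension of $E_{kj}$ and its asymptotics. The eigenfunction keeps its parity, so the normalization at $x=0$ defines a holomorphic family $Y_{kj}$.

**Step 3: The bound.** By Step 1, half of the $L^2$ mass of $S_{kj}$ lies in $|y|\le C\eta^{-1/2}$. On this interval the potential in (2.4) is $O(\eta^{-1})$, so Grönwall's inequality gives $|S_{kj}|\le Ce^{C/\eta}$ there. Since $1/\eta\le|\tau|^{1-\gamma}\le\operatorname{Re}\tau$, the bound holds in $L^2$. Elliptic regularity gives it in $C^N$, at the cost of powers of $|\tau|$, which $e^{\operatorname{Re}\tau}$ absorbs in $\Omega$. ∎

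From now on $k$ and $j$ are fixed, $E=E_{kj}$, and $C$ is increased whenever necessary. Let $\mathcal B$ be the algebra of holomorphic functions on $\Omega$ which are $O(e^{C'\operatorname{Re}\tau})$ for some $C'$. We also use the half-strip
$$\Pi:=\{\operatorname{Re}\tau>C,\ |\operatorname{Im}\tau|<|k\varpi|+1\}\subset\Omega .$$

### 2.3. The radial equation

Set
$$Q_1:=-4imakr+\frac E\tau\mu,\qquad f:=\tau\sqrt Q+\frac{Q_1}{2\sqrt Q}.$$
The coefficients of $Q_1$ are bounded in $\Omega$. Since $Q\equiv4m^2r^2$ modulo $\mu$, the remainder
$$q-f^2=-a^2k^2-\frac{Q_1^2}{4Q}$$
is $O(\mu)$ near the roots of $\mu$. It is bounded at infinity.

Consider a piecewise smooth path which avoids the roots of $Q$. We assume that each of its two ends either tends to a root of $\mu$ with finite length, or tends to infinity in a definite direction. We call the path *admissible*, for a branch of $\sqrt Q$ along it, if for some $\delta>0$
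$$\big|\arg(\sqrt Q\,dr/\mu)\big|\le\pi/2-\delta .$$

**Lemma 2.3.** *Let $\Xi$ be a primitive of $f/\mu$ along an admissible path, holomorphic in $\tau$. For $\tau\in\Pi$ there are solutions $R_\pm$ of (2.2), holomorphic in $\tau$, such that uniformly on the path*
$$R_\pm=f^{-1/2}e^{\pm\Xi}\big(1+O(\tau^{-1})\big),\qquad DR_\pm=\pm f^{1/2}e^{\pm\Xi}\big(1+O(\tau^{-1})\big).$$
*The errors tend to zero at the initial end for $R_+$ and at the final end for $R_-$. In particular, $[R_+,R_-]=-2+O(\tau^{-1})$. For the path $(r_e,\infty)$, with $\sqrt Q>0$, the same holds for all $\tau\in\Omega$.*

*Proof.* We have $f=\sqrt Q\,(\tau+O(1))$ on the path, so $\operatorname{Re}\Xi$ increases along it. The Liouville–Green theorem [O74, Ch. 6, Thm. 11.1], in the variable $\int dr/\mu$, then gives such solutions. The errors are controlled by $e^{\mathcal V}-1$, where
$$\mathcal V=\int\Big|f^{-1/2}D^2(f^{-1/2})-\frac{q-f^2}{f}\Big|\,\Big|\frac{dr}\mu\Big| .$$
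The first factor of the integrand is $O(\mu/\tau)$ near the roots of $\mu$ and $O(1/\tau)$ at infinity. Hence $\mathcal V=O(\tau^{-1})$. The solutions are constructed by a Volterra series, which converges locally uniformly in $\tau$. ∎

The solution $R_+$ is *recessive* at the initial end, meaning that it spans the solutions which decay there. Similarly, $R_-$ is recessive at the final end. By the local theory of singular points, a recessive solution and its asymptotic normalization do not depend on the direction of approach, as long as this stays within the sector of decay. At a simple root of $\mu$, every radial direction is allowed.

## 3. Suitable paths in the complex plane

We first locate $r_1$. From $|r_3|^3+a^2|r_3|=2ma^2$ we get $|r_3|\ge|a|$. Moreover,
$$r_1=\tfrac12|r_3|+i\sqrt{a^2+\tfrac34r_3^2},\qquad |r_1|^2=\frac{2ma^2}{|r_3|}\le2m^2 .$$
Thus $\alpha:=\arg r_1$ satisfies $\sqrt3<\tan\alpha\le\sqrt7$, and so
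$$\pi/3<\alpha<2\pi/5. \tag{3.1}$$

For $r_0\in(r_e,\infty)$, integrals from $r_0$ to $r_1$ are taken along the straight segment, with $\sqrt Q>0$ at $r_0$. The real part of $\int_{r_0}^{r_1}\sqrt Q\,dr/\mu$ takes every real value as $r_0$ varies. We fix $r_0$ so that it vanishes.

Let $\mathbb H$ be the closed upper half-plane, cut along $[r_0,r_1]$. On $\mathbb H$ we use the branch with $\sqrt Q\sim r^2$ at infinity. It is positive on $(-\infty,r_3)$ and $(r_0,\infty)$, negative on $(0,r_0)$, and equal to $-i\sqrt{-Q}$ on $(r_3,0)$. Put
$$\xi(r):=\int_{r_1}^r\frac{\sqrt Q}\mu\,dr .$$

**Lemma 3.1.** *We have*
$$\int_{r_0}^{r_1}\frac{\sqrt Q}{\mu}dr=iT,\qquad \operatorname{Im}\int_{r_0}^{r_1}\frac{r\,dr}{\mu\sqrt Q}=-\frac{T\varpi}{2ma}.$$

*Proof.* Apply Cauchy's theorem to a large half-disc in $\mathbb H$, indented above the roots of $\mu$, and take imaginary parts. The two sides of the cut contribute $-2$ times the integral in question.

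Near the roots of $\mu$ we have $\sqrt Q\equiv-(r^2+a^2)\equiv-2mr$ modulo $\mu$. For the first integrand, the residues therefore sum to $-2m$, and the indentations contribute $2\pi m$. The large arc also contributes $2\pi m$. The interval $(r_3,0)$ contributes $-\int_{r_3}^0\sqrt{-Q}\,dr/\mu$.

For the second integrand, the residues sum to zero and the arc does not contribute in the limit. The interval $(r_3,0)$ contributes $-\int_{r_3}^0|r|\,dr/(\mu\sqrt{-Q})$. ∎

**Proposition 3.2.** *There are admissible paths in $\mathbb H$*

1. *from $r_C$ to $r_e$,*
2. *from $r_C$ to $+\infty$,*
3. *from infinity, in a direction with argument in $(\pi/2,\pi)$, to $+\infty$.*

*The last two pass through a common point $p$ with $\operatorname{Re}\xi(p)<0$. If $|a|=m$, the paths leave $r_C$ towards the left and reach $r_e$ from the right.*

*Proof.* **Step 1: The inequality $\operatorname{Re}\xi(0)<0$.** On the segment $r=sr_1$, $0<s<1$, the equation for $r_1$ gives
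$$Q=a^2r(1-s)\big(s(1+s)r_1+2m(1+s+s^2)\big).$$
Since $|r_1|\le2m$, the last factor has an argument $\psi\in[0,\alpha/2]$.

The argument of $\mu=(r_C-r)(r_e-r)$ decreases along the segment, starting from $0$, and stays above $2\alpha-2\pi$. At the endpoint,
$$a^2\mu(r_1)=(r_1^2+a^2)^2=(2ma^2/r_1)^2 .$$
Its final value is therefore $-2\alpha$. It follows that
$$\arg\Big(-\frac{\sqrt Q\,r_1}{\mu}\Big)=\frac{\alpha+\psi}2+\alpha-\arg\mu\in\Big[\frac{3\alpha}2,\frac{15\alpha}4\Big].$$
By (3.1), this interval lies in $(\pi/2,3\pi/2)$. Hence $\operatorname{Re}\xi$ increases strictly from $0$ to $r_1$, where it vanishes.

**Step 2: The imaginary axis.** Let $r=iy$ with $y>0$, and put $A=a^2-y^2$. Then
$$\frac Q{\mu^2}=-\frac{ia^2}{y}\,\frac{2m+iAy/a^2}{(2m+iA/y)^2}.$$
This has the argument
$$-\frac\pi2+\arctan\frac{Ay}{2ma^2}-2\arctan\frac A{2my}.$$
If $A\ge0$, then $y/a^2\le1/y$, and the argument lies in $(-3\pi/2,-\pi/2]$. If $A<0$, then $y/a^2>1/y$, and it lies in $(-\pi,0)$. So $\sqrt Q/\mu$ is never real, and $\partial_y\operatorname{Re}\xi(iy)\neq0$.

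Near $r=0$ we have
$$\sqrt Q/\mu=-c_0r^{1/2}(1+O(r)),\qquad c_0>0. \tag{3.2}$$
This shows that $\partial_y\operatorname{Re}\xi(iy)>0$.

**Step 3: The first two paths.** If $|a|<m$, the interval $(r_C,r_e)$ is admissible, since $\sqrt Q$ and $\mu$ are both negative on it. If $|a|=m$, take the circle $r=m-(y+iL)^{-1}$, with $L$ large and $y$ decreasing from $+\infty$ to $-\infty$. On it, $dr/\mu=dy$ and $\sqrt Q$ is close to $-2m^2$, so it is admissible.

For the second path, follow the real axis from $r_C$ to a small $\varepsilon>0$. Then follow the chord to $p:=i\varepsilon$, the imaginary axis to $iL$ with $L$ large, and the horizontal half-line to the right. The chord is admissible by (3.2), and the vertical part by Step 2. The half-line is admissible because $\sqrt Q/\mu=1+O(1/L)$ on it. For small $\varepsilon$, Steps 1 and 2 give
$$\operatorname{Re}\xi(0)<\operatorname{Re}\xi(p)<0 .$$

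**Step 4: The third path.** Consider $\xi$ on the second quadrant. It maps $(-\infty,r_3]$ onto a horizontal half-line ending at $\xi(r_3)$. It maps $[r_3,0]$ onto a vertical segment going down to $\xi(0)$. By Step 2, it maps the positive imaginary axis onto a graph over $(\operatorname{Re}\xi(0),\infty)$.

At infinity, $\xi=r+2m\log r+O(1)$ and $\xi'\to1$. By the argument principle, $\xi$ maps the quadrant conformally onto the region above this simple curve.

Since $\operatorname{Re}\xi(p)>\operatorname{Re}\xi(0)$, the region contains the half-line $\xi(p)+e^{i(\pi/2+\delta)}\mathbb R_+$ for small $\delta>0$. Its preimage comes from infinity in the direction $\pi/2+\delta$. We traverse this preimage towards $p$ and then continue along the second path. ∎

## 4. Existence of highly damped modes

For $\tau\in\Omega$, let $V_e$ and $V_+$ be the solutions on $(r_e,\infty)$ which are recessive at $r_e$ and at $+\infty$, normalized to be $1$ at $r_0$. By Lemma 2.3, they form a basis and are holomorphic in $\tau$. With $\sqrt Q>0$, they satisfy
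$$V_{e/+}=\Big(\frac{f(r_0)}{f}\Big)^{1/2}\exp\Big(\pm\int_{r_0}^r\frac f\mu\,dr\Big)\big(1+O(\tau^{-1})\big) \tag{4.1}$$
uniformly on $(r_e,\infty)$.

**Proposition 4.1.** *Suppose that $ak\le0$. There are $d\in\mathbb R$, $\rho_*\ne0$ and sequences*
$$\tau_n=\frac{\pi n}{2T}+d-ik\varpi+o(1),\qquad \rho_n=(-1)^n\rho_*+o(1),$$
*such that, for large $n$,*
$$u_n:=e^{-\tau_nt}\,Y_{kj}(\tau_n)\,(\rho_nV_e+V_+)\big|_{\tau=\tau_n}$$
*is a quasinormal mode. It is on the principal sheet if $k\ne0$.*

*Proof.* Let $\tau\in\Pi$. We give $\sigma=-i\tau$, and also $\sigma-k\omega_H$, the argument close to $-\pi/2$.

**Step 1: The connection problem in the upper half-plane.** On $\mathbb H$, put $\Xi=\int_{r_1}^rf\,dr/\mu$ and fix a branch of $Q^{-1/4}$, hence of $f^{-1/2}$ along our paths.

Let $v_C$ be recessive at $r_C$, and let $v_-$ be recessive at the initial end of the third path. Normalize both to be asymptotic to $f^{-1/2}e^{\Xi}$. Let $v_e$ and $v_+$ be recessive at $r_e$ and $+\infty$, and asymptotic there to $f^{-1/2}e^{-\Xi}$. We regard all four as solutions on the uncut upper half-plane. Note that $v_-$ satisfies the first condition of Definition 1.1.

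Lemma 2.3, applied to the three paths of Proposition 3.2, gives
$$[v_C,v_e],\ [v_C,v_+],\ [v_-,v_+]=-2+O(\tau^{-1}).$$
Evaluating at $p$ gives
$$[v_C,v_-]=O\big(|e^{2\Xi(p)}|\big)=O(e^{-c_1|\tau|}),\qquad c_1>0 .$$
Across the cut, $f$ and $\Xi$ change sign and $f^{-1/2}$ is multiplied by $\pm i$. Lemma 2.3 on $(r_e,\infty)$ therefore gives $|[v_e,v_+]|=2+O(\tau^{-1})$ and
$$\frac{v_e(r_0)}{v_+(r_0)}=\pm i\,e^{-2I}\big(1+O(\tau^{-1})\big),\qquad I:=\int_{r_0}^{r_1}\frac f\mu\,dr .$$
These Wronskians show that $v_C$ and $v_-$ are each a multiple of a solution of the form $v_e-(1+O(\tau^{-1}))v_+$. On $(r_e,\infty)$ we thus have
$$v_C\parallel\rho V_e+V_+,\qquad v_-\parallel\rho_\infty V_e+V_+,$$
where $\rho$ and $\rho_\infty$ are holomorphic in $\tau$ and
$$\rho=\pm i\,e^{-2I}\big(1+O(\tau^{-1})\big),\qquad \rho_\infty=\rho\,\big(1+O(\tau^{-1})\big). \tag{4.2}$$

Now reflect the paths in the real axis. The solution $v_C'$ which is recessive at $r_C$, continued through the lower half-plane, satisfies
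$$v_C'\parallel\rho'V_e+V_+,\qquad \rho'=\pm i\,e^{-2I'}\big(1+O(\tau^{-1})\big),\qquad I':=\int_{r_0}^{\bar r_1}\frac f\mu\,dr. \tag{4.3}$$
The signs in (4.2) and (4.3) are independent of $\tau$.

**Step 2: The horizon condition.** Suppose that $|a|<m$. Up to constants, $v_C$ and $v_C'$ are the continuations of one solution on $(r_C,r_e)$ above and below $r_e$. Hence $\mathcal Mv_C\parallel v_C'$. Since $\mathcal MV_e=e^{i\pi z}V_e$ and $\det\mathcal M=1$, it follows that
$$\mathcal M(\rho V_e+V_+)=e^{-i\pi z}(\rho'V_e+V_+).$$
Therefore
$$(\mathcal M-e^{-i\pi z})(\rho_\infty V_e+V_+)=e^{-i\pi z}Z\,V_e,\qquad Z:=\rho'-\rho_\infty+e^{2\pi iz}(\rho_\infty-\rho).$$
By Lemma 2.1, $v_-$ gives a quasinormal mode whenever $Z(\tau)=0$.

If $|a|=m$, the second condition of Definition 1.1 selects the solution $v_C'$. The same conclusion then holds with $Z:=\rho'-\rho_\infty$.

**Step 3: The zeros of $Z$.** By Proposition 2.2,
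$$\frac f\mu=\tau\frac{\sqrt Q}\mu-\frac{2imakr}{\mu\sqrt Q}+\frac{(j+\frac12)|a|+o(1)}{\sqrt Q}.$$
The integrals of $\sqrt Q/\mu$, $r/(\mu\sqrt Q)$ and $1/\sqrt Q$ from $r_0$ to $\bar r_1$ are the complex conjugates of those from $r_0$ to $r_1$. Lemma 3.1 thus gives
$$I=iT\tau+c_2+o(1),\qquad I-I'=2iT(\tau+ik\varpi-c_3)+o(1),$$
with constants $c_2\in\mathbb C$ and $c_3\in\mathbb R$.

The factor $e^{2\pi iz}$ is bounded in $\Pi$. In both cases of Step 2, (4.2) and (4.3) therefore yield
$$Z/\rho=\pm e^{4iT(\tau+ik\varpi-c_3)}-1+o(1).$$
Rouché's theorem gives zeros $\tau_n$ of the stated form. By (4.2), $\rho_n:=\rho_\infty(\tau_n)$ equals a non-zero constant times $e^{-2iT\tau_n}(1+o(1))$, which is $(-1)^n\rho_*+o(1)$.

Finally, suppose that $ak<0$. Then $\operatorname{Re}\sigma_n\to-k\varpi>0$ and $-k\omega_H>0$, so the modes are on the principal sheet. ∎

*Proof of Theorem 1.5.* For $ak\le0$ this is Proposition 4.1. Complex conjugation maps quasinormal modes to quasinormal modes, replacing $(\sigma,k)$ by $(-\bar\sigma,-k)$ and each argument by $\pi$ minus that argument. This gives the case $ak>0$. ∎

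## 5. Completeness in the domain of outer communication

We now prove the first main result. Steps 2 and 3 follow the usual duality scheme for Runge type approximation.

*Proof of Theorem 1.2.* We pair functions using $dt\,dr\,d\mathrm{vol}_{S^2}$, for which $P$ is symmetric. Let $\Phi$ be a compactly supported distribution on $M$ which annihilates all quasinormal modes with $\operatorname{Im}\sigma<-c$. By the Hahn–Banach theorem, it suffices to show that $\Phi$ annihilates every smooth solution. Choose $t_1$ and $r_e<r'<r''$ with
$$\operatorname{supp}\Phi\subset\{|t|\le t_1,\ r'\le r\le r''\}.$$

**Step 1: Separated solutions with real $\tau$.** Fix $j$ and $k$ with $ak\le0$, and set
$$F(\tau):=\langle\Phi,e^{-\tau t}Y_{kj}V_e\rangle,\qquad G(\tau):=\langle\Phi,e^{-\tau t}Y_{kj}V_+\rangle .$$
By Lemma 2.3 and (2.2), $V_e$, $V_+$ and their derivatives are $O(e^{C'\operatorname{Re}\tau})$ on compact subsets of $(r_e,\infty)$. Together with Proposition 2.2, this shows that $F,G\in\mathcal B$.

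For large $n$ we have
$$0=\langle\Phi,u_n\rangle=\rho_nF(\tau_n)+G(\tau_n).$$
Lemma A.2 gives $F=G=0$. Hence
$$\langle\Phi,e^{-\tau t}Y_{kj}(\tau)R\rangle=0\quad\text{for every solution $R$ of (2.2) with $E=E_{kj}(\tau)$}, \tag{5.1}$$
whenever $\tau$ is real and large.

If $R$ has fixed Cauchy data at $r_0$, the left hand side is real analytic in $\tau\in\mathbb R$. So (5.1) holds for all real $\tau$. Applying this to $\bar\Phi$ gives (5.1) for $ak>0$ as well.

**Step 2: The support of the advanced solution.** The covector $dt$ is timelike, and $|dr/dt|\le\mu/\sqrt Q$ along causal curves. Thus $M$ is globally hyperbolic, with Cauchy time function $t$. Let $\Psi$ be the advanced solution of $P\Psi=\Phi$. It vanishes for $t>t_1$. We claim that
$$\operatorname{supp}\Psi\subset\{r'\le r\le r''\}. \tag{5.2}$$

Let $h\in C_c^\infty(M)$ be supported in $\{r\notin[r',r'']\}$, and let $u$ be the retarded solution of $Pu=h$. Then $\langle\Psi,h\rangle=\langle\Phi,u\rangle$.

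Use a stationary spacelike foliation which crosses the future horizon and agrees with the $t$-slices for large $r$. Energy estimates, iterated over unit time steps, show that the derivatives of $u$ of order at most $N$ are $O(e^{C_Nt})$ as $t\to\infty$, on compact ranges of $r$. For real $\tau<-C_N$ we may therefore define
$$u_\tau(t,\cdot):=\int_{\mathbb R}e^{\tau s}u(t+s,\cdot)\,ds=e^{-\tau t}\hat u .$$
This is a $C^N$ solution of $Pu_\tau=0$ for $r$ near $[r',r'']$.

Expand $\hat u$ in the eigenbasis $Y_{kj}(\tau)$. Its coefficients solve (2.2). If $N$ is large enough, the expansion converges in $C^{N'}$ near $[r',r'']\times S^2$, where $N'$ is the order of $\Phi$. By (5.1), $\langle\Phi,u_\tau\rangle=0$.

The Laplace transform of $s\mapsto\langle\Phi,u(\cdot+s)\rangle$ thus vanishes on a half-line, so this function vanishes identically. Taking $s=0$ proves (5.2).

**Step 3: Holmgren's theorem.** Suppose that $\operatorname{supp}\Psi$ meets $\{t=t_0\}$. By (5.2), the function
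$$\Theta:=r-\varepsilon(t-t_0)^2$$
attains a maximum on $\operatorname{supp}\Psi$, at a point where $\varepsilon(t-t_0)^2\le r''-r'$. At this point $d\Theta=dr+O(\sqrt\varepsilon)\,dt$. This covector is non-characteristic if $\varepsilon>0$ is small, independently of $t_0$.

If $t_0<-t_1-\sqrt{(r''-r')/\varepsilon}$, then $P\Psi=0$ near that point. The coefficients of $P$ are analytic. By Holmgren's theorem [Hö90, Thm. 8.6.5], a distributional solution which vanishes on one side of a non-characteristic hypersurface vanishes near it. This is a contradiction.

Hence $\Psi$ has compact support. For every smooth solution $u$, we conclude that $\langle\Phi,u\rangle=\langle\Psi,Pu\rangle=0$. ∎

## 6. Completeness at the horizon and at null infinity

It remains to prove the second main result.

*Proof of Theorem 1.3.* For $\tau\in\Omega$ and a solution $R$ of (2.2), put
$$A_H(R):=\lim_{r\to r_e}e^{\tau r_*-ik\phi_\sharp}R,\qquad A_I(R):=\lim_{r\to\infty}re^{-\tau r_*}R .$$
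These are the coefficients of the dominant behavior at the two ends. The limits exist locally uniformly in $\tau$, and $A_H(V_e)=A_I(V_+)=0$. The radiation fields of $e^{-\tau t}YR$ are $A_H(R)e^{-\tau s}Y$ and $A_I(R)e^{-\tau s}Y$.

With $\sqrt Q>0$, we have
$$\frac{f-K}{\mu}=-\frac{a^2\tau}{\sqrt Q+r^2+a^2}+O(r^{-2})$$
uniformly on $(r_e,\infty)$. The coefficient of $\tau$ is real and integrable. By (4.1), $A_H(V_+)$ and $A_I(V_e)$ therefore belong to $\mathcal B$ and do not vanish.

Let $(g_H,g_I)$ be a continuous functional which annihilates the radiation fields of all modes with $\operatorname{Im}\sigma<-c$. For $ak\le0$, the functions
$$F:=A_I(V_e)\,\langle g_I,e^{-\tau s}Y_{kj}\rangle,\qquad G:=A_H(V_+)\,\langle g_H,e^{-\tau s}Y_{kj}\rangle$$
belong to $\mathcal B$, by Proposition 2.2. Testing with the modes $u_n$ gives $\rho_nF(\tau_n)+G(\tau_n)=0$ for large $n$. By Lemma A.2, $F=G=0$.

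Both $g_H$ and $g_I$ thus annihilate $e^{-\tau s}Y_{kj}(\tau)$ for large real $\tau$. By real analyticity they do so for all $\tau>0$, and by conjugation for all $k$.

For fixed $\tau>0$, the $Y_{kj}(\tau)$ span a dense subspace of $C^\infty(S^2)$. Now $g_H$ and $g_I$ are tempered distributions supported in $s\ge0$, and we have shown that their Laplace transforms in $s$ vanish for all $\tau>0$. Hence $g_H=g_I=0$, and the Hahn–Banach theorem completes the proof. ∎

## Appendix A. A uniqueness lemma

**Lemma A.1.** *Let $0\ne H\in\mathcal B$ and $L>0$. The zeros of $H$ in $\{|\operatorname{Im}\tau|\le L\}$ with $\operatorname{Re}\tau$ large satisfy $\sum|\tau|^{-1}<\infty$.*

*Proof.* For $\operatorname{Re}\zeta>0$, put $\Lambda(\zeta):=\zeta+A(1+\zeta)^\gamma$. Then
$$\operatorname{Re}\Lambda\ge A\cos(\gamma\pi/2)\,|1+\zeta|^\gamma,\qquad |\Lambda|^\gamma\le(1+A)^\gamma|1+\zeta|^\gamma .$$
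So $\Lambda$ maps the right half-plane into $\Omega$ if $A$ is large. For suitable $C'$, the function $e^{-C'\Lambda}\,H\circ\Lambda$ is bounded and not identically zero. Its zeros therefore satisfy the Blaschke condition
$$\sum\frac{\operatorname{Re}\zeta}{1+|\zeta|^2}<\infty .$$
By Rouché's theorem, each $\tau$ in the strip with large real part equals $\Lambda(\zeta)$ for some $\zeta=\tau+O(|\tau|^\gamma)$. The claim follows. ∎

**Lemma A.2.** *Let $\tau_n=\tau_*+n\Delta+o(1)$ and $\rho_n=(-1)^n\rho_*+o(1)$, where $\Delta>0$ and $\rho_*\ne0$. If $F,G\in\mathcal B$ satisfy*
$$\rho_nF(\tau_n)+G(\tau_n)=0$$
*for all large $n$, then $F=G=0$.*

*Proof.* Suppose not. Up to scaling, at most one linear combination of $F$ and $G$ vanishes identically. Choose three others, with pairwise non-proportional coefficients, and let $0\neq H\in\mathcal B$ be their product.

Since $\sum1/n$ diverges, Lemma A.1 gives, for each $L\in\mathbb N$, an index $n_L\ge L$ such that the disc $|\tau-\tau_{n_L}|<L$ lies in $\Omega$ and contains no zero of $H$. On these discs, $G/F$ is a holomorphic map to the Riemann sphere which omits three fixed values.

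By Montel's theorem, a subsequence of $(G/F)(\tau_{n_L}+\cdot)$ converges locally uniformly on $\mathbb C$. The limit is constant, by the theorems of Hurwitz and Picard. However, the values at $0$ and at $\tau_{n_L+1}-\tau_{n_L}\to\Delta$ are $-\rho_{n_L}$ and $-\rho_{n_L+1}$. These approach opposite non-zero numbers along a further subsequence, which is a contradiction. ∎
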